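# Regularisation by white noise for Schrödinger equations on closed three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $\mathcal M$ be an arbitrary closed Riemannian three-manifold and $\xi$ a spatial white noise on it. We study the Anderson Hamiltonian

$$A\text{ “=” }-\Delta+\lambda\xi+\infty$$

for couplings $\lambda$ above a threshold that depends only on $\mathcal M$. Almost surely, $e^{-itA}$ satisfies a scale-invariant $L^q_tL^\infty_x$ Strichartz estimate on unit time intervals for some $q<4$. Without the noise this estimate fails on the round sphere. We deduce that

$$i\partial_tu=Au+|u|^{p-1}u$$

is globally well-posed for all data of finite energy and every $1<p\leqslant5$, including the energy-critical power. To our knowledge, the corresponding statement for the Laplacian on a general closed three-manifold is open for every $p\in(3,5]$.

## 1 Introduction

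Throughout, $\mathcal M$ is a smooth, closed, connected Riemannian manifold of dimension three, $\xi$ is real white noise on $\mathcal M$, and $A$ is the renormalised operator $-\Delta+\lambda\xi$. We consider the defocusing equation

$$i\partial_tu=Au+F(u),\qquad F(u)=|u|^{p-1}u,\qquad 1<p\leqslant5.\tag{1}$$

Equations of this type were first solved on $\mathbb T^2$ by Debussche and Weber [10]. On $\mathbb T^3$, local solutions with data in the domain of $A$ were obtained in [13]. Zachhuber [27] extended this to a large class of distributional coefficients by parametrising the domain. Uniqueness of global energy solutions in three dimensions is known for Hartree nonlinearities, on $\mathbb T^3$ [11] and on $\mathbb R^3$ [18]. These works treat the noise as a perturbation, so their Strichartz estimates are weaker than those of the Laplacian.

On a general manifold the Laplacian itself is an obstacle. Burq, Gérard and Tzvetkov [7] proved Strichartz estimates with a loss of derivatives, which just suffice for $p=3$. The quintic equation has been solved in special geometries, such as $\mathbb R^3$ [9], $\mathbb T^3$ [14] and $\mathbb S^3$ [19]. The compact cases use explicit knowledge of the spectrum. For a general metric and $p>3$ one has global weak solutions, see e.g. [8], but we know of no well-posedness result in the energy space.

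We show that a sufficiently strong noise removes this obstacle for every metric. We first describe the operator. Fix an even $\vartheta\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. With $\Delta^{-1}$ vanishing on constants, set

$$X=\lambda\Delta^{-1}\xi\in\mathcal C^{\frac12-},\qquad Y=-\Delta^{-1}{:}|\nabla X|^2{:}\in\mathcal C^{1-}.$$

**Proposition 1. (The operator)** *There are constants $c_\varepsilon$ such that $-\Delta+\lambda\vartheta(\varepsilon\sqrt{-\Delta})\xi+c_\varepsilon$ converges in probability, in the norm resolvent sense and along dyadic $\varepsilon\to0$, to a self-adjoint operator $A$ with compact resolvent. Its lowest eigenvalue $e_0$ has an eigenfunction $\varphi>0$ with $\log\varphi-X-Y\in\mathcal C^{\frac32-}$. The form domain is $\varphi H^1$, and*

$$\langle\varphi v,A\varphi v\rangle=\int\varphi^2(|\nabla v|^2+e_0|v|^2).\tag{2}$$

This is the exponential transform of [13, 17, 27], and we claim no novelty for it. A proof on manifolds is in Appendix A.

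A constant added to $A$ only changes the phase of solutions. In the theorems below we therefore normalise $e_0=1$. We write $\mathcal D^s$ for the scale of spaces with norm $\|A^{s/2}u\|_{L^2}$. For dyadic $N$ we put $P_{\leqslant N}=\vartheta(\sqrt A/N)$ and $P_N=P_{\leqslant N}-P_{\leqslant N/2}$.

**Theorem 2. (Scale-invariant Strichartz estimate)** *Let $q=3.97$. There is $\lambda_0=\lambda_0(\mathcal M)$ such that for every $\lambda\geqslant\lambda_0$, almost surely,*

$$\|e^{-itA}P_Nf\|_{L^q([0,1];L^\infty)}\lesssim N^{\frac32-\frac2q}\|f\|_{L^2}\qquad\text{for all }N\text{ and }f.\tag{3}$$

**Theorem 3. (Global well-posedness)** *Let $\lambda\geqslant\lambda_0$. Almost surely, for every $1<p\leqslant5$ and every $u_0\in\mathcal D^1$, equation (1) has a unique solution*

$$u\in C(\mathbb R;\mathcal D^1)\cap L^4_{\rm loc}(\mathbb R;L^\infty)$$

*with $u(0)=u_0$. It depends continuously on $u_0$, and it conserves the mass and the energy*

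$$\mathcal E(u)=\tfrac12\|u\|_{\mathcal D^1}^2+\tfrac1{p+1}\|u\|_{L^{p+1}}^{p+1}.$$

*Its $L^4L^\infty$ norm on any unit time interval is bounded in terms of $\mathcal E(u_0)$. If $u_0\in\mathcal D^2$, then $u\in C(\mathbb R;\mathcal D^2)\cap C^1(\mathbb R;L^2)$.*

**Remark 4.**

i. Normalised zonal harmonics on $\mathbb S^3$ have supremum of order $N$. So (3) is false for $-\Delta$ on $\mathbb S^3$ for every $q<4$, and Theorem 2 is an improvement caused by the noise.

ii. We do not treat small $\lambda$. On the sphere we expect weak noise to leave spectral gaps open, and our argument does not handle spectral edges.

iii. The value of $q$ is not optimised. Only $q<4$ matters for Theorem 3.

Several tools come from other problems. Following a resolvent along characteristics is a method from random matrix theory, see [25]. The Riccati equation for its squared entries appears for band matrices in [12, 26], and operator-valued Dyson equations are studied in [1]. Matrix concentration and self-consistent equations were applied to the lattice Anderson model in [2, 3]. Removing an $\varepsilon$-loss by level sets goes back to Bourgain [4]. The nonlinear part uses Kato's idea of differentiating in time [15], Bourgain's induction on energy [5], and Euclidean limits as in [14]. Like Kwak [16], we take weak limits of the nonlinear solutions themselves.

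**Notation:** The distance on $\mathcal M$ is $d$, and $\mathcal C^\theta$ are the Hölder–Besov spaces. We write $\|\cdot\|_{p\to r}$ for operator norms between Lebesgue spaces, and $\|\cdot\|=\|\cdot\|_{2\to2}$. Operators are identified with their kernels. The pointwise product of two kernels is $T\odot T'$. For symmetric kernels, Schur's test gives

$$\|T\odot T'\|_{p\to p}\leqslant\|T\|_{2\to\infty}\|T'\|_{2\to\infty}.\tag{4}$$

We use the following known results.

- **(F1)** For even $\psi\in C_c^\infty(\mathbb R)$ and $K\geqslant1$, derivatives of order $j$ of the kernel of $\psi(\sqrt{-\Delta}/K)$ are $O(K^{3+j}(1+Kd)^{-n})$ for all $n$. In normal coordinates, its difference from the Euclidean kernel obeys the same bounds with an extra factor $K^{-1}+|x|+|y|$. Its diagonal is $a_\psi K^3+O_{C^\infty}(K)$. See [7, 24].
- **(F2)** For $\chi\in C_c^\infty(\mathbb R)$ and $|t|\leqslant c/N$, the kernel of $e^{it\Delta}\chi(-\Delta/N^2)$ is $O(N^3(1+N^2|t|)^{-3/2})$ [7].
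- **(F3)** The projector $1_{[j,j+1]}(\sqrt{-\Delta})$ has norm $O(\langle j\rangle^{1/4})$ from $L^2$ to $L^4$, and $O(\langle j\rangle)$ from $L^2$ to $L^\infty$ [23].
- **(F4)** By (2), $e^{-tA}$ has a positive kernel with Gaussian upper bounds [22]. Hence, for $\chi\in C_c^\infty(\mathbb R)$, the kernel of $\chi(A/N^2)$ is $O(N^3(1+Nd)^{-4})$ [6]. In particular Bernstein's inequalities hold for $P_N$.
- **(F5)** Every solution in $C\dot H^1\cap L^{10}_{t,x}$ of $i\partial_tU=-\Delta U+|U|^4U$ on $\mathbb R^3$ extends globally, conserves energy and scatters. Its $L^{10}_{t,x}$ norm is bounded in terms of its energy [9].

## 2 Motivation behind the proof

A wave of frequency $N$ is scattered by the noise after a time of order $1/(\lambda^2N)$, that is, after a distance of order $\lambda^{-2}$. For large $\lambda$ this happens before it sees the global geometry. In unit time it is scattered about $N$ times, so a perturbative expansion around $-\Delta$ is of no use.

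We instead switch on the noise gradually, as a Brownian motion in an auxiliary time $s\in[0,1]$. Meanwhile the spectral parameter descends from height $N$ to height $1$, at a speed that almost cancels the Itô drift of the resolvent $R$. Geodesic loops make this speed depend on the point $x$. We determine it in Section 4, after removing the renormalisation in Section 3.

Along the flow, $S=\lambda^2R\odot\bar R'$ approximately solves $\dot S=S^2$. Initially $S$ is close to the transition operator of a geodesic random flight, which has a spectral gap on every connected manifold. Section 5 uses this gap to show that resolvents at distant energies decorrelate. Section 6 turns that decorrelation into (3).

Geodesic loops could also partially refocus a wave at times of order $1/N$. We therefore do not use an extinction lemma as in [14]. A two-sided almost orthogonality estimate, Proposition 11, replaces it in Section 7.

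## 3 Separating the small scales of the noise

In Sections 3–5 and 6.1, $A$ is the operator of Proposition 1 without the normalising shift. Let $N$ be large and dyadic, and put

$$\alpha=\tfrac1{100},\qquad L=N^{1+4\alpha},\qquad\Sigma=\vartheta(\sqrt{-\Delta}/L),\qquad c_L=\frac{\lambda^2}{(2\pi)^3}\int_{\mathbb R^3}\frac{\vartheta(|k|/L)}{|k|^2}dk.$$

With an independent white noise $\xi'$, set $\xi^\flat=\Sigma\xi+(\Sigma-\Sigma^2)^{1/2}\xi'$ and $\xi^\sharp=\xi-\xi^\flat$. These fields are independent, with covariances $\Sigma$ and $1-\Sigma$. By Proposition 1, the operator $A_0=A-\lambda\xi^\flat-c_L$ is a function of $\xi^\sharp$. We write

$$G=(N^2-\Delta)^{-1},\quad G_0=(N^2+A_0)^{-1},\quad\Gamma=N^2G,\quad\Gamma_0=N^2G_0,\quad\Pi=1_{[0,N\log N]}(\sqrt{-\Delta}).$$

**Lemma 5.** *Almost surely, for all large $N$, we have $N^2+A_0>0$ and, for $2\leqslant p\leqslant r\leqslant\infty$,*

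$$\|\Gamma_0-\Gamma\|_{p\to r}\leqslant N^{-\frac12-\alpha+\frac3p-\frac3r},\qquad\|\Pi(\Gamma_0-\Gamma)\Pi\|\leqslant N^{-1-\alpha},\qquad\|\Gamma_0\|_{L^2\to\mathcal C^{1/4}}\leqslant N^3.$$

**Proof.** In this proof, $O(\cdot)$ allows a factor $N^{0+}$ and refers to $L^\infty$ for functions. Bounds on Gaussian polynomials hold almost surely, by hypercontractivity and Borel–Cantelli.

Split $X=X^\flat+X^\sharp$ according to the noise. By (F1), $X^\sharp=O(L^{-1/2})$, $\nabla X^\flat=O(L^{1/2})$, $\xi^\flat=O(L^{3/2})$ and $\mathbb E|\nabla X^\flat|^2=c_L+O(1)$. Put

$$W=X^\flat+\Sigma(\log\varphi-X),\qquad\rho=\varphi e^{-W}.$$

Proposition 1 gives $\rho=1+X^\sharp+O(L^{-1})$ and $\nabla W=\nabla X^\flat+O(1)$. Inserting $e^{-W}v$ in (2), we find

$$\langle\rho v,A_0\rho v\rangle=\int\rho^2|\nabla v|^2+\langle V,|v|^2\rangle,\qquad V=\operatorname{div}b+V_0,$$

where

$$\begin{aligned}b&=(\rho^2-1)\nabla W=2X^\sharp\nabla X^\flat+O(L^{-1/2}),\\V_0&=\Delta W+\rho^2(|\nabla W|^2+e_0-\lambda\xi^\flat-c_L)\\&=-\Sigma{:}|\nabla X|^2{:}-2X^\sharp\Delta X^\flat+{:}|\nabla X^\flat|^2{:}+O(L^{1/2}).\end{aligned}$$

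In particular $b=O(1)$ and $V_0=O(L)$. Thus

$$G_0=\rho\,(N^2-\Delta+\mathcal P)^{-1}\rho,\qquad\mathcal P=-\operatorname{div}(\rho^2-1)\nabla+N^2(\rho^2-1)+V.$$

The operators $\nabla G^{1/2}$ and $NG^{1/2}$ are uniformly bounded on $L^a$ for $1<a<\infty$. So $G^{1/2}\mathcal PG^{1/2}$ is $O(L^{-1/2})$ on each $L^a$. A Neumann series and Sobolev embedding give positivity and the first and third bounds. For $(p,r)=(2,2)$, $(2,\infty)$ and $(\infty,\infty)$ one takes $a=2$, $a=4$ and $a$ large respectively, and then interpolates.

The same series gives, on $L^2$,

$$\Gamma_0-\Gamma=(\rho-1)\Gamma+\Gamma(\rho-1)-N^{-2}\Gamma\mathcal P\Gamma+O(L^{-1}).$$

Fix a large integer $j$. By the Leibniz rule, both $\|\Pi h\Pi\|$ and $N^{-2}\|\Pi\operatorname{div}h\nabla\Pi\|$ are $O(\|\Gamma^jh\|_\infty)$. Since $X^\sharp$ has frequencies at least $L$, both $\Gamma^j(\rho-1)$ and $\Gamma^j(\rho^2-1)$ are $O(L^{-1})$. The expansions of $b$ and $V_0$ combine to

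$$\Gamma^jV=-\Gamma^j{:}|\nabla X^\sharp|^2{:}+O(L^{1/2}).$$

This Wick square has covariance $\lesssim d^{-2}(1+Ld)^{-10}$, so the first term has variance $\lesssim N^3/L$. Hence $\Gamma^jV=O(N^{1-2\alpha})$, which proves the second bound. ☐

Until the end of Section 6.1 we condition on a realisation of $\xi^\sharp$ for which these conclusions hold. All estimates are uniform in that realisation.

## 4 The Dyson equation

Let $J\subset(0,\infty)$ be any compact interval and let $E,E'\in N^2J$. A prime means that $E$ is replaced by $E'$. Implicit constants and the lower threshold for $N$ may depend on $\lambda$ and $J$. The letter $\delta$ denotes any quantity bounded by $Ce^{-c\lambda^2}$, with $C,c$ depending only on $\mathcal M$.

Let $\Theta(x,y)$ be the volume density in normal coordinates. Let $\chi_0$ be a cutoff equal to $1$ on $[0,r_0]$ and supported below the injectivity radius. For $\operatorname{Im}k\geqslant1$ put

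$$G_k=(-\Delta-k^2)^{-1},\qquad F_k(x,y)=\chi_0(d)\,\Theta^{-1/2}\frac{e^{ikd}}{4\pi d}.$$

In polar coordinates, $\Delta(\Theta^{-1/2}f(r))=\Theta^{-1/2}(f''+2f'/r)+f\Delta\Theta^{-1/2}$. Consequently

$$G_k=F_k-G_k\mathcal R_k,\qquad\sup_y\|\mathcal R_k(\cdot,y)\|_2\lesssim1+|k|e^{-r_0\operatorname{Im}k}.\tag{5}$$

Since $\|G_k\|\leqslant(|k|\operatorname{Im}k)^{-1}$, we get $\|G_k\|_{2\to\infty}\lesssim(\operatorname{Im}k)^{-1/2}$ and

$$|k|\,\|G_k-F_k\|_{2\to\infty}+\|G_k-F_k\|_{1\to\infty}\lesssim1+|k|e^{-r_0\operatorname{Im}k}.\tag{6}$$

The constants here depend only on $\mathcal M$. From now on

$$\mu=\frac{\lambda^2\sqrt E}{4\pi},\qquad k^2=E+i+i\mu,\qquad\kappa=\frac{\lambda^2}{8\pi},$$

so that $k=\sqrt E+i\kappa+O(1/N)$.

**Lemma 6. (Dyson equation)** *For $\lambda\geqslant\lambda_0$ there is $m=m(\cdot\,;E)\in C(\mathcal M)$, with $\|m-i\mu\|_\infty\leqslant\delta\mu$ and $\|\partial_E^lm\|_\infty\lesssim_lN^{1-l}$, such that $M=(-\Delta-E-i-m)^{-1}$ satisfies*

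$$m(x)=\lambda^2\Big((M-G)(x,x)-\frac N{4\pi}\Big).\tag{7}$$

*Moreover $\|M-F_k\|_{2\to\infty}\leqslant\delta$, $\|M-G\|_{1\to\infty}\lesssim N$ and $\|M-G\|_{1\to4}\lesssim N^{1/4}$.*

**Proof.** Uniformly in $\beta\geqslant0$ and $|\nu|\geqslant1$, the operator with kernel $\chi_0^2\Theta^{-1}d^{-2}e^{(i\nu-\beta)d}$ satisfies

$$\big\|\chi_0^2\Theta^{-1}d^{-2}e^{(i\nu-\beta)d}\big\|\lesssim|\nu|^{-1/2}.\tag{8}$$

Indeed, the mixed Hessian of $d$ does not vanish. After rescaling, Hörmander's $L^2$ estimate for oscillatory integrals in one variable bounds the part $d\sim r$ by $r(r|\nu|)^{-1/2}$. Summing over dyadic $r$ gives (8).

Write $m=i\mu+f$. Then (7) reads

$$f=f_0+\lambda^2(G_k\odot G_k)f+\lambda^2\operatorname{diag}(G_kfMfG_k),$$

where $\|f_0\|_\infty\leqslant\delta\mu$ by (6), used for $k$ and for $iN$. The operator $T=\lambda^2F_k\odot F_k$ has norm at most $1+o(1)$ on $L^\infty$. By (8) its norm is $o(1)$ on $L^2$, hence on $L^4$. It is also bounded from $L^4$ to $L^\infty$, so $\|T^2\|_{\infty\to\infty}=o(1)$. By (4) and (6), $1-\lambda^2G_k\odot G_k$ therefore has an inverse of norm at most $3$ on $C(\mathcal M)$.

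The last term of the equation is holomorphic in $f$ and bounded by $3\|f\|_\infty^2/\mu$ for $\|f\|_\infty\leqslant\mu/2$. The contraction principle gives a locally unique solution with $\|f\|_\infty\leqslant\delta\mu$. The argument still works if $E$ moves in a complex disc of radius $c\mu$, with the displacement treated as part of $f$. Cauchy's estimates then bound the derivatives.

Finally, $M-F_k=M(fF_k-\mathcal R_k)$ and $|F_k-G|\lesssim\min(N,1/d)$. By (F3), $\|M\|_{2\to4}\lesssim\|G_k\|_{2\to4}\lesssim N^{-3/4}$. The remaining bounds follow from (5). ☐

**Lemma 7. (Spectral gap)** *There is $\gamma\in(0,\frac12)$ with $\gamma\geqslant c\lambda^{-C}$, where $c,C$ depend only on $\mathcal M$, such that for $\lambda\geqslant\lambda_0$:*

i. *$\|\lambda^2M\odot M\|\leqslant\delta$ and $\|\lambda^2M\odot\bar M'\|\leqslant2$;*

ii. *$\|\lambda^2(M\odot\bar M')h\|_2\leqslant(1-\gamma)\|h\|_2$ whenever $\int h=0$;*

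iii. *$\|M\odot\bar M'\|\lesssim(1+|E-E'|/N)^{-1/10}$.*

**Proof.** Part (i) follows from (4), (8) and Lemma 6.

For (ii), let $\nu=\sqrt E-\sqrt{E'}$. Up to an error $\delta$ in norm, $\lambda^2M\odot\bar M'$ equals

$$T_\nu h(x)=\int_0^\infty2\kappa e^{(i\nu-2\kappa)r}\int_{S_x\mathcal M}h(\exp_xr\theta)\frac{d\theta}{4\pi}\,dr.$$

Let $e^{ir\mathcal X}$ be the unitary group of the geodesic flow on $L^2(S\mathcal M)$. By time reversal, the inner integral is the compression of $\cos(r\mathcal X)$ to $L^2(\mathcal M)$. Thus $T_\nu$ is the compression of $g_\nu(\mathcal X)$, where

$$g_\nu(t)=\frac12\sum_\pm\frac{2\kappa}{2\kappa-i\nu\pm it}.$$

One of $|\nu\pm t|$ is at least $|t|$, so $|g_\nu|^2\leqslant\frac12(1+g_0)$. Hence

$$\|h\|_2^2-\|T_\nu h\|_2^2\geqslant\tfrac12\langle h,(1-T_0)h\rangle\geqslant c\kappa^3\iint_{d\leqslant1/\kappa}|h(x)-h(y)|^2.$$

Since $\mathcal M$ is connected, chaining balls of radius $1/(4\kappa)$ bounds this below by $c\kappa^{-C}\|h\|_2^2$ when $\int h=0$. For large $\lambda$ this polynomial gap dominates $\delta$.

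For (iii), suppose $|\nu|$ is large. Let $b=|\nu|^{1/5}$ and $\tilde G=G_{\sqrt E+ib}$. The resolvent identity gives $M=\tilde G+\tilde GV\tilde G$ with $\|V\|\lesssim b^2N$, and likewise for $M'$. By (4), the terms of $M\odot\bar M'$ containing a lone $\tilde G$ or $\tilde G'$ are $O(b^{-1/2})$. Write the bilinear form of the remaining term as a trace and apply Cauchy–Schwarz. This bounds it by

$$Cb^4N^2\sup_{\|h\|_2=1}\|\tilde Gh\tilde G'\|_{HS}^2\lesssim b^2\|\operatorname{Im}\tilde G\odot\operatorname{Im}\tilde G'\|\lesssim b^2|\nu|^{-1/2},$$

where we used (6) and (8). ☐

**Lemma 8.** *Let $R_0=(A_0-E-i-m)^{-1}$ and $Z^0=|G_k|^{1/2}\Gamma^{-1/2}$. Then $R_0=Z^0BZ^0$ with $\|B\|\lesssim1$, and*

$$\|R_0-M\|_{2\to\infty}+N^{-1}\|(R_0-G_0)-(M-G)\|_{1\to\infty}\lesssim N^{-\alpha}\log N.$$

**Proof.** First take $R_*=(A_0-k^2)^{-1}$. With $\theta=N^2/(k^2+N^2)$ and $T_0=(\theta-\Gamma_0)^{-1}$ we have

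$$N^2R_*=\theta^2T_0-\theta=\theta T_0\Gamma_0=\Gamma_0+\Gamma_0T_0\Gamma_0.$$

The same identities link $G_k$ to $T=(\theta-\Gamma)^{-1}$. The weight $w=|T|^{1/2}\asymp NZ^0$ satisfies $1\lesssim w\lesssim N^{1/2}$ and $\|w(1-\Pi)\|\lesssim1$. Lemma 5 gives $\|w(\Gamma_0-\Gamma)w\|\lesssim N^{-\alpha}$, so $T_0=T+w\,O(N^{-\alpha})\,w$. By (F3) and Lemma 5,

$$\|w\Gamma\|_{1\to2}^2\lesssim N^3\log N,\qquad\|w(\Gamma_0-\Gamma)\|_{1\to2}\lesssim N^{3/2-\alpha}.$$

This proves the claims for $(R_*,G_k)$ in place of $(R_0,M)$, and also $\|R_*-G_k\|\lesssim N^{-1-\alpha}$. They pass to $(R_0,M)$ by the Neumann series in $f=m-i\mu$, which has ratio $\delta$. ☐

## 5 A local law

Write $\lambda^2\Sigma=\sum_ia_i\otimes a_i$ with finitely many real functions $a_i$. Let $B_s=\sum_i\beta_i(s)a_i$, with independent Brownian motions $\beta_i$ such that $B_1=\lambda\xi^\flat$. For $0\leqslant s\leqslant1$ define

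$$A_s=A_0+B_s+sc_L,\qquad z_s=E+i+(1-s)m,\qquad R=R_s(E)=(A_s-z_s)^{-1}.$$

The kernel of $R$ is symmetric, and $R_1=(A-E-i)^{-1}$. Itô's formula gives

$$dR=-R\,dB\,R+RDR\,ds,\qquad D=\lambda^2\Sigma\odot R-c_L-m.\tag{9}$$

Put $\eta=1+(1-s)N$ and $\Lambda=(N/\eta)^{1/2}$. Then $\|R\|\lesssim\eta^{-1}$ and $1-s\leqslant\Lambda^{-2}$. For $\theta>0$,

$$\int_0^s\Lambda^{2+\theta}\lesssim\Lambda_s^\theta,\qquad\int_0^1\Lambda^2\lesssim\log N,\qquad\int_0^1\Lambda^{2-\theta}\lesssim1.\tag{10}$$

We write $\mathsf X\lessapprox\Phi$ if $\mathbb P(\mathsf X>N^\varepsilon\Phi)=O(N^{-n})$ for all $\varepsilon,n>0$, uniformly in the parameters. The identity $R=G_0+G_0(N^2+z_s-B_s-sc_L)R$ and Lemma 5 give crude bounds for all expressions built from $R$, polynomial in $N$ and $\|B_s\|_\infty$. They also bound the Hölder norms in $x,y$ and the derivatives in $E$. For such expressions, $\lessapprox$ is equivalent to a bound $N^\varepsilon\Phi$ in every $L^n(\mathbb P)$. Suprema over $x,y,E$ can be included by using nets. We do both without comment.

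We need the noncommutative Khintchine–Burkholder inequality [21] in the following form. For a martingale $\mathsf M=\sum_i\int\mathsf M_i\,d\beta_i$ of Hilbert–Schmidt operators,

$$\mathbb E\sup_s\|\mathsf M_s\|^{2n}\lesssim_n\mathbb E\Big[\Big(\int\Big\|\sum_i\mathsf M_i^*\mathsf M_i\Big\|+\Big\|\sum_i\mathsf M_i\mathsf M_i^*\Big\|\Big)^{n-1}\int\sum_i\|\mathsf M_i\|_{HS}^2\Big].\tag{11}$$

To prove it, pass to the self-adjoint dilation. The drift of $\operatorname{Tr}\mathsf M^{2n}$ is then at most $n(2n-1)\operatorname{Tr}(\mathsf M^{2n-2}\sum\mathsf M_i^2)$, and Hölder's and Doob's inequalities conclude.

Finally, set

$$\Gamma_s=N^2(A_s+N^2)^{-1},\quad\psi_y=R\delta_y,\quad u_y=(R-G_0)\delta_y,\quad U=(R-G_0)-(M-G).$$

**Proposition 9. (Local law)** *Uniformly in $s,E,E',x,y$,*

$$\|U\|_{1\to\infty}+\|D\Gamma_s\|\lessapprox N^{1-\alpha},\qquad\|R\|_{2\to\infty}\lessapprox\Lambda,\tag{12}$$

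$$\|u_y\|_4^2+\|\Sigma^{1/2}(\psi_x\psi_y)\|_2\lessapprox N^{1-\alpha}\Lambda,\tag{13}$$

$$\|R\odot\bar R'\|\lessapprox\Lambda^2\big(N^{-\alpha/4}+(1+|E-E'|/\eta)^{-1/10}\big).\tag{14}$$

**Proof.** We follow two kinds of operators $S$, each with a projection $\mathsf P=1-\mathsf Q$.

- For $S=S^+=\lambda^2R\odot R$ we take $\mathsf Q=0$.
- For $S=\lambda^2R\odot\bar R'$ we take $\mathsf Qh=b\int bh/\int b^2$, where $b=m-\bar m'$. This is within $\delta$ of the orthogonal projection onto constants.

Let $\sigma_s=\|\mathsf PS\mathsf P\|$. Lemmas 7 and 8 give $\sigma_0\leqslant1-\gamma/2$. So the solution of $\dot{\bar\sigma}=(1+\gamma/4)\bar\sigma^2$ with $\bar\sigma_0=\sigma_0$ satisfies $\bar\sigma_s\lesssim\sigma_0$ on $[0,1]$. We stop the flow when, for some $E,E'$, equality first holds in one of

$$\|B_s\|_\infty\leqslant N^\alpha L^{3/2},\qquad\|U\|_{1\to\infty}\leqslant N^{1-\alpha/2},\qquad\sigma_s\leqslant\bar\sigma_s+N^{-\alpha/4}\Lambda^2.\tag{15}$$

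All three inequalities are strict at $s=0$, and $\sup_s\|B_s\|_\infty\lessapprox L^{3/2}$. We shall improve the other two up to the stopping time.

*Step 1: first consequences of (15).* We have $|R-G_0|\lesssim N$. The identity $\operatorname{Im}R(x,x)=\int\operatorname{Im}z_s|\psi_x|^2$ therefore gives $\|R\|_{2\to\infty}\lesssim\Lambda$. By Lemma 5 and the resolvent identity,

$$\|\Gamma_s-\Gamma\|_{p\to r}\lesssim N^{-\frac13+\frac3p-\frac3r}\quad(2\leqslant p\leqslant r\leqslant\infty),\qquad\|N^{-2}\Gamma_s-G_0\|_{1\to\infty}\lesssim N^{2/3}.\tag{16}$$

Put $\omega=(Nd(x,x'))^{1/2}+N^{-1/3}$. Then $\Gamma_s(x,\cdot)-\Gamma_s(x',\cdot)$ is $O(\omega)$ in $L^1$ and $O(N^{3/2}\omega)$ in $L^2$. From

$$R=\Gamma_s\big(N^{-2}+(1+N^{-2}z_s)R\big)\tag{17}$$

we obtain

$$\|\psi_x-\psi_{x'}\|_2\lesssim\omega\Lambda,\qquad\|u_x-u_{x'}\|_\infty\lesssim\omega N.\tag{18}$$

The second bound also holds for $M-G$, by the same argument. Note that $\int\Sigma(x,x')dx'=1$ and $\int|\Sigma(x,x')|\omega^2dx'\lesssim N^{-4\alpha}$.

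*Step 2: the drift.* Let $D_0$ be multiplication by $\lambda^2U(x,x)$. By (7),

$$\frac{D-D_0}{\lambda^2}=\Sigma\odot(G_0-G)+\Big[\Sigma\odot G-\frac{c_L}{\lambda^2}+\frac N{4\pi}\Big]+\big[\Sigma\odot(R-G_0)-\operatorname{diag}(R-G_0)\big].$$

The first term is $O(L^{3/2}N^{-1})$ by (4). The two brackets are $O(L)$, so by (16) their products with $\Gamma_s-\Gamma$ are $O(LN^{-1/3})$.

It remains to apply the brackets to $h=\Gamma g$. By (6), $G=\frac1{4\pi d}-\frac N{4\pi}+O(N^2d+1)$. In normal coordinates at $x$, (F1) lets us replace $\Sigma$ by its Euclidean kernel in the singular term, at a cost $O(1)$. That kernel is radial, so the linear term in the Taylor expansion of $h$ along geodesics cancels. The first bracket thus contributes $O(L^{-1}\|(N^2-\Delta)h\|_2)=O(N^2L^{-1}\|g\|_2)$. The second contributes $O(N^{1-2\alpha}\|g\|_2)$, by (18) and $\|\nabla h\|_2\leqslant N\|g\|_2$. Using also (17),

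$$\|(D-D_0)\Gamma_s\|\lesssim N^{1-\alpha},\qquad\|(D-D_0)\psi_y\|_2\lesssim N^{1-\alpha}\Lambda,\qquad\|D\psi_y\|_2\lesssim N^{1-\alpha/2}\Lambda.\tag{19}$$

*Step 3: the Riccati equation.* Write $S=\lambda^2R\odot\tilde R$, with $\tilde R=R$ or $\tilde R=\bar R'$. We claim that, in operator norm,

$$dS=d\mathsf M+\big(S^2+O(N^{-\alpha/2}\Lambda^4)\big)ds,\qquad\sup_{s'\leqslant s}\|\mathsf M_{s'}\|\lessapprox N^{-\alpha/2}\Lambda_s^2.\tag{20}$$

By (19), $\|RDR\|_{2\to\infty}\lesssim N^{-\alpha/2}\Lambda^3$, so (4) handles the terms containing $D$. The Itô cross term has bilinear form $\lambda^4\iint\Sigma\,\Phi_g\Phi_h$, where $\Phi_h(w,w')=\int\psi_wh\tilde\psi_{w'}$. By (18),

$$|\Phi_h(w,w')-\Phi_h(w,w)|^2\lesssim\omega^2\Lambda^2\|\psi_wh\|_2^2.$$

Hence this term equals $S^2+O(N^{-2\alpha}\Lambda^4)$.

The coefficients of $\mathsf M$ are multiples of $(Ra_iR)\odot\tilde R$ and of the same expression with the factors exchanged. Since $\Sigma\leqslant1$,

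$$\sum_i\|((Ra_iR)\odot\tilde R)h\|_2^2\lesssim\int\|\psi_w\tilde R(\psi_wh)\|_2^2\,dw\lesssim\Lambda^2\sup_w\|\psi_w\tilde R\|^2\,\|h\|_2^2.$$

Split $\psi_w=U\delta_w+(M-G)\delta_w+G_0\delta_w$, and use $\|R\|_{2\to4}\lesssim(\Lambda/\eta)^{1/2}$. This gives

$$\|\psi_w\tilde R\|\lesssim N^{1-\alpha/2}\eta^{-1}+N^{1/4}(\Lambda/\eta)^{1/2}+N^{-1/2}\Lambda\lesssim N^{-\alpha/2}\Lambda^2.$$

The kernels are symmetric, so their adjoints obey the same bound. Now (10) and (11) prove (20).

When $\mathsf Q\neq0$, put $v=z_s-\bar z_s'=E-E'+2i+(1-s)b$. The resolvent identity and (7) give

$$Sv=\lambda^2\operatorname{diag}(R-\bar R')=b+O(N^{1-\alpha/2}).$$

We have $\|\mathsf Pv\|_2\leqslant\delta\|\mathsf Qv\|_2$ and $\|\mathsf Qv\|_2\gtrsim|E-E'|+\eta$. Since $\mathsf Pb=0$ and $\mathsf Qv$ spans the range of $\mathsf Q$,

$$\|\mathsf PS\mathsf Q\|=\|\mathsf QS\mathsf P\|\leqslant\delta\sigma_s+O(N^{-\alpha/2}\Lambda^2),\qquad\|S\|\lesssim\frac N{|E-E'|+\eta}+\sigma_s+N^{-\alpha/2}\Lambda^2.\tag{21}$$

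Insert $\mathsf PS^2\mathsf P=(\mathsf PS\mathsf P)^2+\mathsf PS\mathsf QS\mathsf P$ in (20). As $\delta\ll\gamma$, for both kinds of $S$ we get

$$\sigma_s\leqslant\sigma_0+(1+\gamma/4)\int_0^s\sigma^2+e_s,\qquad e_s\lessapprox N^{-\alpha/2}\Lambda_s^2.$$

By (15), $(\sigma-\bar\sigma)_+^2\leqslant N^{-\alpha/2}\Lambda^4$. Gronwall's inequality then gives $(\sigma-\bar\sigma)_+\lessapprox N^{-\alpha/2}\Lambda^2$, which improves the third condition in (15). Estimate (14) follows from (21) and Lemmas 7 and 8.

*Step 4: the $L^4$ norm.* The quadratic variation of $u_y(x)$ has rate $Q(x)=\lambda^2\|\Sigma^{1/2}(\psi_x\psi_y)\|_2^2$. Split $\psi_y=u_y+G_0\delta_y$. Since $\|G_0\delta_y\|_2\lesssim N^{-1/2}$ and $\|\Sigma^{1/2}\|_{1\to2}\lesssim L^{3/2}$,

$$\sup_x\|\Sigma^{1/2}(\psi_xG_0\delta_y)\|_2^2\lesssim N^{1+12\alpha},\qquad\int\|\psi_xG_0\delta_y\|_2^2\,dx\lesssim\Lambda^2N^{-1}.\tag{22}$$

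The other part of $Q$ is at most $2S|u_y|^2$, with $S=\lambda^2R\odot\bar R$. Using (15), (21) and $\|\mathsf Q\|_{1\to2}\lesssim1$, we get

$$\|Q\|_2\lesssim(1+N^{-\alpha/4}\Lambda^2)\|u_y\|_4^2+\Lambda^4+N^{6\alpha}\Lambda.$$

By (19), $\|RD\psi_y\|_4\lesssim N^{(1-\alpha)/2}\Lambda^{5/2}$. Itô's formula and Hölder's inequality bound the drift of $\|u_y\|_4^{4n}$ by

$$C_n\big(\|u_y\|_4^{4n-1}\|RD\psi_y\|_4+\|u_y\|_4^{4n-2}\|Q\|_2\big).$$

At $s=0$, Lemmas 6 and 8 give $\|u_y\|_4\lessapprox N^{1/2-\alpha}$. The coefficient $1+N^{-\alpha/4}\Lambda^2$ has bounded integral. Gronwall's inequality for the stopped moments and (10) therefore give $\|u_y\|_4^2\lessapprox N^{1-\alpha}\Lambda$. Together with (22), this proves (13).

*Step 5: the entries.* By (13) and Burkholder's inequality, the martingale part of $U(x,y)$ is $\lessapprox N^{1-\alpha}$, uniformly in time. So is its initial value. By (19), the drift of the function $D_0$ is $S^+D_0+O(N^{1-\alpha}\Lambda^2)$. Interpolating (15) with (4), for $2\leqslant r<\infty$,

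$$\|S^+\|_{r\to r}\lesssim(1+N^{-\alpha/4}\Lambda^2)^{2/r}\Lambda^{2-4/r}.$$

This has bounded integral by (10), so $\|D_0\|_{L^r}\lessapprox N^{1-\alpha}$. Taking $d(x,x')\leqslant N^{-2}$ in (18) gives $\|D_0\|_{L^\infty}\lesssim N^{6/r}\|D_0\|_{L^r}+N^{2/3}$. Since $r$ is arbitrary, $\|D_0\|_{L^\infty}\lessapprox N^{1-\alpha}$.

The drift $\int\psi_xD\psi_y$ of $U(x,y)$ is now $\lessapprox N^{1-\alpha}\Lambda^2$. Hence $\|U\|_{1\to\infty}\lessapprox N^{1-\alpha}$, which improves the second condition in (15). The flow thus reaches $s=1$ outside an event of probability $O(N^{-n})$ for every $n$, and (12)–(14) hold. ☐

## 6 Completing the proof of Theorem 2

### 6.1 An estimate with an $\varepsilon$-loss

Let $q_0=4/(1+\alpha)<q$ and $\mathfrak n=N^{3/2-2/q_0}$, so that $\mathfrak n^2=N^{2-\alpha}$. Define

$$\mathfrak K_s(J)=\sup_{\|f\|_2=1}\|\Gamma e^{-itA_s}1_{N^2J}(A_s)f\|_{L^{q_0}([0,1/\eta];L^\infty)}.$$

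An operator function $T(E)$ acts as a Fourier multiplier in time, by $e^{-itE}f\mapsto e^{-itE}T(E)f$. We write $[\![T]\!]$ for its norm from $L^{q_0'}(\mathbb R;L^1)$ to $L^{q_0}(\mathbb R;L^\infty)$.

Let $J'$ be a compact interval in the interior of $J$. Let $\chi=\chi(E/N^2)$ be a smooth cutoff supported in that interior and equal to $1$ near $J'$. Put

$$Z=|A_s-E-i\eta|^{-1/2}\Gamma_s^{-1/2}.$$

**Lemma 10. (Transference)** *Whenever (16) holds,*

$$\|\chi\Gamma Z\|_{L^2_{t,x}\to L^{q_0}L^\infty}\lesssim(\mathfrak K_s(J)+\mathfrak n)\log N,\qquad\mathfrak K_s(J')^2\lesssim[\![\chi^2\Gamma R_s\Gamma]\!].$$

**Proof.** On the spectrum outside $N^2J$ we have $|\chi Z|\lesssim1/N$. Since $\|\Gamma\|_{2\to\infty}\lesssim N^{3/2}$, Bernstein's inequality in time bounds this part by $\mathfrak n$.

For the other part write $\chi Zg=e^{-itA_s}h(t)$. Then $\hat h$ is supported in $|\tau|\lesssim N^2$, and $\int(|\tau|+\eta)\|\hat h\|_2^2\,d\tau\lesssim\|g\|_2^2$. Partition $\mathbb R$ into intervals $I$ of length $1/\eta$. Take Schwartz cutoffs $\rho_I\geqslant1$ on $I$, adapted to $I$ and with Fourier support in $|\tau|\lesssim\eta$. Fourier inversion and Cauchy–Schwarz give

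$$\|\Gamma e^{-itA_s}h\|_{L^{q_0}(I;L^\infty)}^2\lesssim\mathfrak K_s(J)^2\log N\int(|\tau|+\eta)\|\widehat{\rho_Ih}\|_2^2\,d\tau.$$

The integrals on the right sum to $O(\|g\|_2^2)$. This proves the first bound.

For the second, note that $\operatorname{Im}R=R^*(\operatorname{Im}z_s)R\gtrsim\eta|A_s-E-i\eta|^{-2}$. By $TT^*$, the multiplier $\chi\Gamma\eta^{1/2}|A_s-E-i\eta|^{-1}$ maps $L^2_{t,x}$ to $L^{q_0}L^\infty$ with squared norm $\lesssim[\![\chi^2\Gamma R\Gamma]\!]$. The function $\rho_I\Gamma e^{-itA_s}1_{N^2J'}(A_s)f$ is the image of a function of norm $O(\|f\|_2)$. ☐

The first bound also holds for $-\Delta$ and $Z^0$, and the corresponding constant $\mathfrak K$ is $O(\mathfrak n)$ by (F2). With Lemma 8, the second bound then gives $\mathfrak K_0(J)\lessapprox\mathfrak n$ for every $J$. We now prove that

$$\mathfrak K_s(J)\lessapprox\mathfrak n\qquad\text{for all }s\text{ and }J.\tag{23}$$

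Let $\nabla$ denote differentiation with respect to the potential $B$. Differentiating (9) gives $d\nabla^jR=\nabla^{j+1}R[dB]+\nabla^j(RDR)ds$. Fix an integer $n>1+8/\alpha$. Iterating $n$ times, for $r\in[0,1]$,

$$R_r=\sum_{j<n}I_j^{0,r}(\nabla^jR_0)+\sum_{j<n}\int_0^rI_j^{s,r}\big(\nabla^j(RDR)_s\big)ds+\int_{0<s_n<\dots<s_1<r}\nabla^nR_{s_n}[dB_{s_n},\dots,dB_{s_1}].\tag{24}$$

Here $I_j^{s,r}(T)$ is the $j$-fold Itô integral over $[s,r]$ of a symmetric form $T$ that is frozen at time $s$.

Let $\zeta_1,\dots,\zeta_j$ be independent copies of $B_r-B_s$, independent of the past. Up to a constant, $I_j^{s,r}(T)$ has the law of the conditional expectation of $T[\zeta_1,\dots,\zeta_j]$ given the past and $\sum\zeta_l$. By Jensen's inequality it suffices to estimate $T[\zeta_1,\dots,\zeta_j]$.

*The first two sums.* Call an operator $\mathsf Y$ admissible if

$$\|\Gamma_s^{-1}\mathsf Y\|\lessapprox\eta^{-1/2},\qquad\|\mathsf Y\|_{2\to\infty}\lessapprox N^{1/2}.$$

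Apply (12) on an interval larger than $J$. It shows that the spectral measure of $A_s$ at any point gives mass $\lessapprox N\eta$ to intervals of length $\eta$ near $N^2J$. Away from $N^2J$ we use $\|\Gamma_s\|_{2\to\infty}\lesssim N^{3/2}$. It follows that $(A_s-E-i\eta)^{-1}Z^{-1}$ is admissible. By the resolvent identity, so is $RZ^{-1}$.

Let $\zeta$ be a further independent copy of $B_r-B_s$. Its covariance is $\lesssim\Lambda^{-2}$, so (11) gives

$$\|T_1^{\mathsf T}\zeta T_2\|\lessapprox\Lambda^{-1}\big(\|T_1\|\,\|T_2\|_{2\to\infty}+\|T_1\|_{2\to\infty}\|T_2\|\big)\tag{25}$$

for $T_1,T_2$ equal to $R$ or admissible, with each norm replaced by its stated bound. Each row of $R\zeta\mathsf Y$ is a Gaussian vector with second moment $\lesssim\Lambda^{-2}\|R\|_{2\to\infty}^2\|\mathsf Y\|_{2\to\infty}^2$. Together with (17) and (25), this shows that $R\zeta\mathsf Y$ is admissible whenever $\mathsf Y$ is.

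We also have, for $l\geqslant1$,

$$\|R\zeta_1R\cdots\zeta_lR\|_{1\to\infty}\lessapprox N^{1-\alpha}.\tag{26}$$

For $l=1$ this is (13). The induction step holds because $\int\psi_x\zeta h$ has variance $\lessapprox\|h\|_\infty^2$.

Every term of $\nabla^jR_0[\zeta_1,\dots,\zeta_j]$ with $j\geqslant1$ has the form $Z\mathsf Y_1^{\mathsf T}\zeta\mathsf Y_2Z$ with admissible $\mathsf Y_1,\mathsf Y_2$. Its middle factor is $\lessapprox1$ by (25). Also $\|Z^{-1}R_0Z^{-1}\|\lesssim1$.

Every term of $\nabla^j(RDR)[\zeta_1,\dots,\zeta_j]$ has the form $Z\mathsf Y_1^{\mathsf T}\tilde D\mathsf Y_2Z$. Here $\tilde D$ is either $D$, or the pointwise product of $\lambda^2\Sigma$ with a kernel as in (26). In both cases the middle factor is $\lessapprox N^{1-\alpha}/\eta=N^{-\alpha}\Lambda^2$.

Suppose $\mathfrak K_s(J)\lessapprox\Phi$ uniformly in $s$, for a deterministic $\Phi\geqslant\mathfrak n$. By Lemma 10 and (10), the first two sums in (24) then contribute $\lessapprox\mathfrak n^2+N^{-\alpha}\Phi^2$ to $[\![\chi^2\Gamma R_r\Gamma]\!]$.

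*The remainder.* Let $\mathcal K(t,x,y)$ be the convolution kernel that comes from the last term of (24), and let $\phi_x=R\Gamma\delta_x$. Applying Burkholder's inequality in Hilbert space $n$ times, and using $\Sigma\leqslant1$, we get

$$\|\mathcal K(t,x,y)\|_{L^{2a}(\mathbb P)}^2\lesssim_a\int_0^1\Lambda^{-2(n-1)}\|\mathcal I_s\|_{L^a(\mathbb P)}\,ds,$$

where

$$\mathcal I_s=\int_{\mathcal M^n}\Big|\int\chi^2e^{-itE}\phi_x(w_1)R(w_1,w_2)\cdots R(w_{n-1},w_n)\phi_y(w_n)\,dE\Big|^2dw.$$

By (13), $\|\phi_x\|_4^2\lessapprox N^{1-\alpha}\Lambda$. Expanding the square and using (14),

$$\mathcal I_s\lessapprox N^{2-2\alpha}\Lambda^2\iint\|R\odot\bar R'\|^{n-1}dE\,dE'\lessapprox N^{4-2\alpha}\eta\,\Lambda^{2n}.$$

By Lemma 6, each derivative in $E$ costs at most $O(1/\eta)$ in the crude bounds. Integration by parts therefore bounds the moments of $\mathcal I_s$ by $C_lN^C(\eta|t|)^{-l}$ for every $l$, with $C$ independent of $l$. So only the $s$ with $\eta\leqslant N^\varepsilon/|t|$ matter, and they have measure at most $N^{\varepsilon-1}/|t|$. Since $\eta\Lambda^2=N$ and $\eta\geqslant1$,

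$$\sup_{x,y}|\mathcal K(t,x,y)|\lessapprox N^{2-\alpha}|t|^{-1/2}(1+|t|)^{-1}.$$

As $q_0<4$, this is $\lessapprox\mathfrak n^2$ in $L^{q_0/2}(\mathbb R)$. Young's inequality bounds the contribution of the remainder by the same quantity.

We have shown that $\mathfrak K_s(J)\lessapprox\Phi$ implies $\mathfrak K_s(J')\lessapprox\mathfrak n+N^{-\alpha/2}\Phi$. The trivial bound $\Phi=N^{3/2}$ holds for every $J$, so finitely many iterations prove (23).

Finally we remove the factor $\Gamma$. For $f$ in the range of $1_{N^2J}(A)$, write $f=\Gamma\Gamma_1^{-1}f+(\Gamma_1-\Gamma)\Gamma_1^{-1}f$. By (16) the second term can be absorbed. Lemma 5 and Borel–Cantelli now give, almost surely and for every $\varepsilon>0$,

$$\|e^{-itA}P_Nf\|_{L^{q_0}([0,1];L^\infty)}\lesssim_\varepsilon N^{\frac32-\frac2{q_0}+\varepsilon}\|f\|_2.\tag{27}$$

### 6.2 Almost orthogonality and removal of the loss

For a finite measure $g$ on $\mathbb R\times\mathcal M$, of total variation $\|g\|_1$, put

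$$\mathcal Q_N(g)=\Big\|\int e^{itA}P_N\,g(dt)\Big\|_2^2.$$

**Proposition 11. (Almost orthogonality)** *Almost surely the following holds. Let $g_1,\dots,g_\ell$ have time supports in an interval $I$ with $|I|\leqslant1$, at mutual distances at least $TN^{-2}$. Then each of $\mathcal Q_N(\sum g_j)$ and $\sum\mathcal Q_N(g_j)$ is at most $C$ times the other, plus*

$$C\big(T^{-3/2}+N^{-\alpha/2}+|I|\big)N^3\Big(\sum\|g_j\|_1\Big)^2.$$

*The constant $C$ does not depend on $N,T,I$ or $\ell$.*

**Proof.** Write $P_N=\chi(A/N^2)$. The normalising shift of $A$ multiplies $g$ by a phase and changes $\chi$ by $O(N^{-2})$, so we may ignore it. Let $\hat g(E)=\int e^{itE}g(dt)$. Expand the square in $\mathcal Q_N(g)$ and insert the factor $e^{-|t-t'|}$. This gives

$$\tilde{\mathcal Q}_N(g)=\frac1\pi\int\big\langle\hat g,\chi(A/N^2)^2\operatorname{Im}R_1(E)\,\hat g\big\rangle\,dE.$$

By (F4), $|\mathcal Q_N-\tilde{\mathcal Q}_N|\lesssim|I|N^3\|g\|_1^2$. Also $\mathcal Q_N\lesssim\tilde{\mathcal Q}_N$, because a test function equal to $1$ on $[-1,1]$ has Fourier transform $O((1+\tau^2)^{-1})$.

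By (F4), the spectral measure of $A$ at any point gives mass $O(K^3)$ to $(-\infty,K^2]$. Replacing $\chi(A/N^2)$ by $\chi(E/N^2)$ therefore costs $O(N\log N)\|g\|_1^2$. By (12) and Borel–Cantelli, replacing $R_1$ by $M$ costs $O(N^{3-\alpha/2})\|g\|_1^2$.

Choose $\Psi(\tau)\asymp(1+\tau^2)^{-1}$ with $\hat\Psi$ supported in $[-c,c]$, where $c$ is as in (F2). As quadratic forms,

$$\operatorname{Im}M=M^*(1+\operatorname{Im}m)M\asymp N|G_k|^2\asymp N^{-1}\Psi\big((E+\Delta)/N\big).$$

Replacing $\chi(E/N^2)$ by $\chi(-\Delta/N^2)$ now costs $O(N^2\log N)\|g\|_1^2$. Up to errors $O(N^{3-\alpha/2})\|g\|_1^2$, the form $\tilde{\mathcal Q}_N$ is thus comparable to the form $\mathcal Q_N^0$ with kernel

$$\hat\Psi(N(t-t'))\,e^{i(t-t')\Delta}\chi(-\Delta/N^2)^2.$$

By (F2) this kernel is $O(N^3(1+N^2|t-t'|)^{-3/2})$. Hence $\mathcal Q_N^0(\sum g_j)-\sum\mathcal Q^0_N(g_j)$ is bounded by the stated error. ☐

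**Proof. (of Theorem 2)** Let $\|f\|_2=1$ and $h(t)=N^{-3/2}\|e^{-itA/N^2}P_Nf\|_\infty$ for $t\in[0,N^2]$. Then $h\lesssim1$, and we must show that $\|h\|_{L^q}\lesssim1$.

Let $\mathcal T\subset[0,N^2]$ have measure $\sigma\geqslant1$. The preceding proof gives $\mathcal Q_N(g)\lesssim\mathcal Q_N^0(g)+N^{3-\alpha/2}\|g\|_1^2$. By duality, this bound and (27) give respectively

$$\Big(\int_{\mathcal T}h\Big)^2\lesssim\sigma+N^{-\alpha/2}\sigma^2,\qquad\int_{\mathcal T}h\lesssim_\varepsilon N^\varepsilon\sigma^{1-1/q_0}.$$

Use the first for $\sigma\leqslant N^{\alpha/2}$ and the second otherwise. The decreasing rearrangement of $h$ is then $O_\varepsilon((1+\sigma)^{-1/q_0+\varepsilon})$, uniformly in $N$. This belongs to $L^q$ because $q>q_0$. ☐

## 7 Application to the nonlinear equation

We fix a realisation for which Theorem 2 and Proposition 11 hold, and normalise $e_0=1$. Letters from the preceding sections are now reused.

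### 7.1 Strong solutions and a normal form

A strong solution is one in $C\mathcal D^2\cap C^1L^2$. Such solutions conserve mass and energy. They exist locally for data in $\mathcal D^2\subset L^\infty$, as in [13, 27].

To see this for all $p$, truncate $F$ to a globally Lipschitz function. The mild solution is then Lipschitz in time with values in $L^2$ [20, Theorem 6.1.6]. Integration by parts in Duhamel's formula shows that it is strong. The truncation is inactive for a short time.

For two solutions, Gronwall's inequality gives

$$\|(u-v)(t)\|_2\leqslant\|(u-v)(t_0)\|_2\exp\Big(C\Big|\int_{t_0}^t\|u\|_\infty^{p-1}+\|v\|_\infty^{p-1}\Big|\Big).\tag{28}$$

Applied to time translates, this controls $\|\partial_tu\|_2$. Since $u=(A+|u|^{p-1})^{-1}i\partial_tu$, positivity of the heat kernel gives $|u|\leqslant A^{-1}|\partial_tu|$. Hence $\|u\|_\infty\lesssim\|\partial_tu\|_2$. So a strong solution continues as long as its $L^4L^\infty$ norm is finite.

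Fix $\mathcal E_*>0$ and consider strong solutions of energy at most $\mathcal E_*$. Constants may depend on $\mathcal E_*$, so $\|u\|_{\mathcal D^1}+\|\partial_tu\|_{\mathcal D^{-1}}\lesssim1$. The nonlinearity does not preserve $\mathcal D^1=\varphi H^1$, because $\varphi$ is rough. We correct for this with a change of variables. For a small dyadic $\varepsilon_0$ put

$$u_K=P_{\leqslant\varepsilon_0K}u,\qquad\Omega=\sum_KA^{-1}P_KF(u_K),\qquad\tilde u=u+\Omega,\qquad\mathcal R=(i\partial_t-A)\tilde u.$$

**Lemma 12. (Normal form)** *If $\varepsilon_0$ is small enough, then at every time*

$$\|\Omega\|_\infty\leqslant\tfrac12\|u\|_\infty,\qquad\|\Omega\|_{\mathcal D^1}\lesssim1,\qquad\|\mathcal R\|_{\mathcal D^1}\lesssim\|u\|_\infty^{p-1}.$$

*For $p=5$ we also have $\sup_K\|P_K\mathcal R\|_{6/5}\lesssim1$.*

**Proof.** We have $\|u_K\|_\infty\lesssim\min((\varepsilon_0K)^{1/2},\|u\|_\infty)$, and $u_K=0$ for $\varepsilon_0K<1$. Thus

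$$\|\Omega\|_\infty\lesssim\sum_KK^{-2}\|u_K\|_\infty^p\lesssim\varepsilon_0^2\|u\|_\infty.$$

Next, $K^{-1}\|F(u_K)\|_2\lesssim K^{-1}(1+\|u_K\|_\infty^2\|u_K\|_6^3)$ is summable by Bernstein's inequality. This bounds $\Omega$ in $\mathcal D^1$. Finally,

$$\mathcal R=\sum_K\Big(P_K\big(F(u)-F(u_K)\big)+iA^{-1}P_K\partial_tF(u_K)\Big).$$

The $K$-th term is bounded in $\mathcal D^1$ by $C\|u\|_\infty^{p-1}(K\|u-u_K\|_2+K^{-1}\|\partial_tu_K\|_2)$, and the bracket is bounded in $\ell^2$. The last claim holds because $u$, $u_K$ and $K^{-2}\partial_tu_K$ are bounded in $L^6$. ☐

On an interval $I$ with $|I|\leqslant1$, Theorem 2 and Duhamel's formula give

$$\|P_K\tilde u\|_{L^r(I;L^\infty)}\leqslant K^{\frac12-\frac2r}b_K\quad(q\leqslant r\leqslant\infty),\qquad\|b\|_{\ell^2}\lesssim1+\int_I\|u\|_\infty^{p-1}.\tag{29}$$

Suppose also that $h_K(t)=\|P_K\tilde u(t)\|_\infty\leqslant\beta K^{1/2}$ for all $K$ in some set. Then the sum over that set obeys

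$$\Big\|\sum h_K\Big\|_{L^4(I)}\lesssim\beta^\theta\|b\|_{\ell^2}^{1-\theta}\tag{30}$$

for some $\theta\in(0,\frac12)$. This uses $q<4$. Indeed, interpolation gives $\|h_K\|_r\leqslant K^{1/2-2/r}\beta^\theta b_K^{1-\theta}$ for all $r$ near $4$. In $\int h_{K_1}h_{K_2}h_{K_3}h_{K_4}$ with $K_1\leqslant\dots\leqslant K_4$, put the first factor in $L^{4+}$ and the last in $L^{4-}$. This gains a power of $K_1/K_4$, and Schur's test gives (30).

Taking $\beta=\|b\|_{\ell^2}$ yields

$$\|u\|_{L^4(I;L^\infty)}\lesssim1+|I|^{\frac{5-p}4}\|u\|_{L^4(I;L^\infty)}^{p-1}.$$

For $p<5$, a continuity argument now proves the following proposition.

**Proposition 13.** *There are $\tau>0$ and $B<\infty$ such that every strong solution of energy at most $\mathcal E_*$ satisfies $\|u\|_{L^4(I;L^\infty)}\leqslant B$ on each compact interval $I$ of existence with $|I|\leqslant\tau$.*

### 7.2 The energy-critical case

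Let $p=5$.

**Lemma 14. (Bubbles)** *If $|I|\leqslant1$ and $\|u\|_{L^4(I;L^\infty)}=1$, there are a frequency $K$, a point $x$ and an interval $I'\subset I$ of length $cK^{-2}$ such that $|P_Ku(t,x)|\geqslant cK^{1/2}$ on $I'$. In particular, for $t\in I'$,*

$$\|u(t)\|_\infty\gtrsim K^{1/2},\qquad\|u(t)\|_{L^2(B(x,C/K))}\gtrsim K^{-1}.\tag{31}$$

**Proof.** We have $\|\tilde u\|_{L^4L^\infty}\geqslant\frac12$, and the frequencies below $c|I|^{-1/2}$ contribute at most $\frac14$. By (30), $\|P_K\tilde u(t)\|_\infty\gtrsim K^{1/2}$ for some $t\in I$ and some $K\gtrsim|I|^{-1/2}$.

By the definition of $\Omega$, either $P_Ku(t)$ or some $u_{K'}(t)$ with $K'\sim K$ has supremum $\gtrsim K^{1/2}$. In both cases a dyadic block of $u(t)$ of comparable frequency has such a supremum. The lower bound persists for a time $cK^{-2}$, since $\|\partial_tP_Ku\|_\infty\lesssim K^{5/2}$. Finally, (31) follows from (F4) and $\|u\|_6\lesssim1$. ☐

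**Proof. (of Proposition 13 for $p=5$)** We find $c_0=c_0(\mathcal E_*)>0$ such that, for $\mathcal E\leqslant\mathcal E_*$, the assertion for energies up to $\mathcal E-c_0$ implies it for energies up to $\mathcal E$. This suffices, since the assertion is vacuous for negative energies.

Let $B\geqslant1$ be the bound at energy $\mathcal E-c_0$, and suppose that the assertion fails at $\mathcal E$. For any integer $m$ there are then solutions $u_n$ on intervals $I_n$, of energy at most $\mathcal E$, with $|I_n|\to0$ and $\int_{I_n}\|u_n\|_\infty^4=m$. We reach a contradiction for large $m$. Implicit constants do not depend on $m$ or $B$ unless this is indicated. We pass to subsequences freely and often omit $n$.

Split $I_n$ into $m$ intervals on which the norm is $1$. Lemma 14 gives a bubble in each. Let $N=N_n\to\infty$ be the largest of their frequencies. We may assume that $K/N$ converges for each bubble. We call the bubble *high* if the limit is positive, and *low* otherwise.

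*Step 1: using the induction hypothesis.* Let $t_*$ be a time in a bubble of frequency $N$. Let $v$ be the solution with $v(t_*)=e^{-A/N^2}u(t_*)$. Since $\|P_Nu(t_*)\|_2\gtrsim1/N$, the kinetic energy drops by a fixed positive amount.

By Schur's test, $\|e^{-A/N^2}\|_{6\to6}\leqslant\|e^{-A/N^2}1\|_\infty$. This tends to $1$, by (F4) and because $\varphi$ is a continuous positive eigenfunction. Thus $\mathcal E(v)\leqslant\mathcal E-c_0$ for large $n$, which defines $c_0$. Hence $v$ exists on $I_n$ and $\|v\|_{L^4L^\infty}\leqslant B$.

By (28), $\|u-v\|_{L^\infty L^2}\lesssim_{m,B}1/N$. Theorem 2 then gives $\|P_K(u-v)\|_{L^qL^\infty}\lesssim_{m,B}K^{3/2-2/q}/N$. For $K>N$ we apply (29) to $u$ and $v$ separately, together with $\|P_K\Omega\|_\infty\lesssim K^{1/2-2/q}\|u\|_\infty^{4/q}$. Summing over $K$,

$$\|u-v\|_{L^qL^\infty}\lesssim_{m,B}N^{\frac12-\frac2q}.$$

Let $\mathcal T=\{t\in I_n:\|u(t)\|_\infty\geqslant\varepsilon N^{1/2}\}$. At each time, $\|u\|_\infty$ is at most $2\|v\|_\infty$ or at most $2\|u-v\|_\infty$. For $\varepsilon=\varepsilon(m,B)$ small we obtain

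$$\int_{I_n\setminus\mathcal T}\|u\|_\infty^4\lesssim B^4+C_{m,B}\,\varepsilon^{4-q}\lesssim B^4,\qquad|\mathcal T|\lesssim_{m,B}N^{-2}.\tag{32}$$

A low bubble lasts much longer than $|\mathcal T|$. By (31) it contributes at least $c$ to this integral. So there are $O(B^4)$ low bubbles.

*Step 2: Euclidean limits.* For a high bubble at $(t_n,x_n)$, consider

$$N^{-1/2}\varphi(x_n)\,\frac u\varphi\big(t_n+N^{-2}t,\exp_{x_n}(y/N)\big).\tag{33}$$

These functions are bounded in $L^\infty(\dot H^1\cap L^6)$ on expanding balls. They are equicontinuous in time with values in $L^2_{\rm loc}$. So they converge in $C_{\rm loc}L^2_{\rm loc}$, on the limiting time interval, to some $U\in L^\infty\dot H^1\cap L^4L^\infty$.

By (2) and the continuity of $\varphi$, the limit solves the Euclidean quintic equation. Since $F(U)\in L^1\dot H^1$, we have $U\in C\dot H^1\cap L^{10}_{t,x}$. Thus (F5) gives $\|U\|_{L^{10}}\lesssim1$. By (31) and conservation of energy, $\|\nabla U(t)\|_2\gtrsim1$ at all times.

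Group the high bubbles into classes according to whether $N^2|t_n-t_n'|$ stays bounded. Each class has $O(1)$ members, for two reasons:

- Bubbles at bounded rescaled distance in space have the same limit $U$, up to symmetries. By (31) they make disjoint contributions of size $c$ to $\iint|U|^{10}$.
- Bubbles at diverging rescaled distance carry disjoint portions of the kinetic energy at a common time.

Discard the first class and choose one bubble in each of the others. This gives $\ell\geqslant cm-CB^4$ bubbles, at times $t^1<\dots<t^\ell$, whose limits $U^j$ are defined for all negative times.

*Step 3: test functions.* The backward scattering state $\Psi^j$ of $U^j$ satisfies $\|\nabla\Psi^j\|_2\gtrsim1$. Choose $\psi^j\in C_c^\infty(\mathbb R^3)$ with $\|\nabla\psi^j\|_2=1$ and $\operatorname{Re}\langle\nabla\Psi^j,\nabla\psi^j\rangle\geqslant c$. Let $f^j$ be the function on $\mathcal M$ whose rescaling (33) is $\psi^j$. Put $w^j=e^{it^jA}f^j$.

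We have $\|f^j\|_{\mathcal D^1}\to1$, $\|f^j\|_2\lesssim_\psi N^{-1}$ and $\|f^j\|_1\lesssim_\psi N^{-5/2}$. Freezing $\varphi$ in (2) and integrating by parts gives

$$|\langle f^j,g\rangle_{\mathcal D^1}|\lesssim_\psi N\|g\|_2+o(1)\|g\|_{\mathcal D^1}.$$

We can therefore fix a large dyadic $\varrho$ such that the part of each $w^j$ outside the frequencies $[4N/\varrho,\varrho N/4]$ has $\mathcal D^1$ norm at most $1/\ell$ for large $n$. Put

$$\|g\|_*^2=\sum_{N/\varrho\leqslant K\leqslant\varrho N}K^2\|P_Kg\|_2^2,\qquad s^j=t^j-2TN^{-2},\qquad y(t)=e^{itA}\tilde u(t).$$

From now on $o(1)$ refers to $n\to\infty$ followed by $T\to\infty$.

As in Step 2, the rescalings of $e^{-itA}w^j$ converge weakly to $e^{it\Delta}\psi^j$. Their gradients converge strongly, because both linear flows conserve the corresponding norm. Hence

$$\langle u(s^j),e^{-is^jA}w^j\rangle_{\mathcal D^1}=\langle\nabla\Psi^j,\nabla\psi^j\rangle+o(1),\qquad\|e^{-is^jA}w^j\|_6=o(1).$$

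Since $\|F(u_K)\|_{6/5}\lesssim1$, the pairing of $\Omega(s^j)$ with $e^{-is^jA}w^j$ is $o(1)+O(1/\ell)$. So for large $\ell$,

$$\operatorname{Re}\langle y(s^j),w^j\rangle_{\mathcal D^1}\geqslant c/2.\tag{34}$$

*Step 4: counting the high bubbles.* By Duhamel's formula, $y(s^j)-y(s^{j-1})=L_j+H_j$. Here $H_j$ is the integral of $-ie^{itA}\mathcal R$ over $[s^{j-1},s^j]\cap\mathcal T$, and $L_j$ is the integral over the rest of $[s^{j-1},s^j]$. Lemma 12 and (32) give

$$\sum_j\|L_j\|_{\mathcal D^1}\lesssim B^4,\qquad\Big\|\sum_jH_j\Big\|_{\mathcal D^1}\lesssim B^4.$$

We check that Proposition 11 applies to the $H_j$ at each frequency $K\in[N/\varrho,\varrho N]$.

First we separate the time supports. Around each $t^j$, the rescaled indicator function of $\mathcal T$ has an integrable weak limit, by (32). So $\mathcal T$ meets $\{|t-s^j|\leqslant TN^{-2}\}$ in measure $o(1)N^{-2}$. By the last bound of Lemma 12, removing these windows changes each $H_j$ by $o(1)$ in $\|\cdot\|_*$.

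Next we reduce to integrable sources. The source $(P_{K/2}+P_K+P_{2K})\mathcal R$ is bounded in $L^{6/5}$. Split it at height $\sigma K^{5/2}$. On $\mathcal T$, the small part is $O_{m,B,\varrho}(\sigma^{2/5}K^{-1})$ in $L^1L^2$. The large part is $O_{m,B,\varrho}(\sigma^{-1/5}K^{-5/2})$ in $L^1_{t,x}$.

Apply Proposition 11 to the large parts and let $\sigma\to0$ last. Apply it also to the measures $\delta_{t^j}\otimes f^j$. For every set $S$ of indices we get

$$\Big\|\sum_{j\in S}H_j\Big\|_*^2\asymp\sum_{j\in S}\|H_j\|_*^2\quad\text{up to }o(1),\qquad\Big\|\sum_{j\in S}w^j\Big\|_{\mathcal D^1}^2\lesssim|S|.\tag{35}$$

In particular $\sum_j\|H_j\|_*^2\lesssim B^8$. By the pigeonhole principle there is a set $S$ of $\lfloor\sqrt\ell/2\rfloor$ consecutive indices with

$$\sum_{j\in S}\big(\|L_j\|_{\mathcal D^1}+\|H_j\|_*^2\big)\lesssim B^8\ell^{-1/2}.$$

Let $j_0=\min S$. By (35), $\|y(s^j)-y(s^{j_0})\|_*\lesssim B^8\ell^{-1/4}$ for $j\in S$. For large $\ell$, (34) then gives $\operatorname{Re}\langle y(s^{j_0}),w^j\rangle_{\mathcal D^1}\geqslant c/4$ for all $j\in S$. Summing over $S$ and using (35) yields $|S|\lesssim|S|^{1/2}$. This is false once $m$ is large. ☐

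**Proof. (of Theorem 3)** By Proposition 13 and the continuation criterion, strong solutions are global and satisfy the stated $L^4L^\infty$ bound.

Approximate $u_0\in\mathcal D^1$ by data in $\mathcal D^2$. By (28), the corresponding solutions converge in $C_{\rm loc}L^2$. The limit lies in $L^\infty\mathcal D^1\cap L^4_{\rm loc}L^\infty$, solves (1) and conserves mass. It is unique in this class by (28). Weak lower semicontinuity gives $\mathcal E(u(t))\leqslant\mathcal E(u_0)$. Uniqueness and time reversal give equality.

Both terms of $\mathcal E$ are weakly lower semicontinuous. So weak convergence in $\mathcal D^1$ together with convergence of the energy implies strong convergence. With (28), this shows that $(t,u_0)\mapsto u(t)$ is continuous from $\mathbb R\times\mathcal D^1$ to $\mathcal D^1$. ☐

## A Construction of the operator

**Proof. (of Proposition 1)** Define $X_\varepsilon,Y_\varepsilon$ from the regularised noise. By (F1), the covariance $\mathsf C_\varepsilon$ of $X_\varepsilon$ satisfies, uniformly in $\varepsilon$,

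$$\mathbb E|X_\varepsilon(x)-X_\varepsilon(y)|^2\lesssim d,\qquad|\nabla_x\mathsf C_\varepsilon|\lesssim1,\qquad|\nabla_x\nabla_y\mathsf C_\varepsilon|\lesssim d^{-1}.$$

Let $\phi_x^r$ be an $L^1$-normalised test function at scale $r$ around $x$. Bounds $O(r^\theta)$ on all moments of $\langle T_\varepsilon,\phi_x^r\rangle$ give uniform bounds in $\mathcal C^{\theta-}$, by Besov embedding. In each case below, dominated convergence in the Wick expansions gives convergence against a fixed test function. Convergence in probability in $\mathcal C^{\theta-}$ follows. We omit $\varepsilon$ from the notation.

*Products with $X$.* Wick's theorem gives

$$\mathbb E\big|\langle(X-X(x))^j\,{:}|\nabla X|^2{:},\phi_x^r\rangle\big|^2\leqslant C^{j+1}j!\,r^{j-2}.$$

Indeed, a pairing with $a\leqslant2$ contractions between gradients is bounded by $C^{j+1}r^{j-2}(r/d)^a$. The case $j=0$ shows that $Y$ converges in $\mathcal C^{1-}$. By hypercontractivity we can sum the exponential series. So $(e^{2X}-e^{2X(x)})\Delta Y$ has size $r^{-1/2}$ when tested against $\phi_x^r$. Now

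$$\nabla e^{2X}\cdot\nabla Y=\operatorname{div}\big((e^{2X}-e^{2X(x)})\nabla Y\big)-(e^{2X}-e^{2X(x)})\Delta Y.$$

The first product on the right is classical, and its divergence has size $r^{-1/2-}$. Hence $\nabla e^{2X}\cdot\nabla Y$ converges in $\mathcal C^{-\frac12-}$.

*The centred square of $\nabla Y$.* The covariance of $|\nabla Y|^2$ at $x,x'$ is a sum of integrals over four points. Two of them are joined to $x$, and two to $x'$, by factors $d^{-2}$. The remaining factor is bounded by $ab$, where each of $a,b$ is the product of $d^{-1}$ over a perfect matching of the four points. The matching for $b$ joins the two sides.

Use $ab\leqslant a^{2-\theta}+b^{2+\theta'}$ with conjugate exponents and small $\theta>0$. The first term gives a bounded integral, and the second gives $O(d(x,x')^{-2\theta'})$. So $|\nabla Y|^2-\mathbb E|\nabla Y|^2$ converges in $\mathcal C^{0-}$.

*The expectations.* Apply $|\nabla e|^2=-e\Delta e+\frac12\Delta e^2$ to the eigenfunctions of $\Delta$, and use the diagonal expansion in (F1). This shows that $\mathbb E|\nabla X|^2$ is a constant plus a uniformly convergent function.

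The function $\mathbb E|\nabla Y|^2(x)$ is an integral over two points $y,y'$. In normal coordinates at $x$, subtract its Euclidean counterpart on a fixed ball, which does not depend on $x$. By (F1), the difference of the integrands has the integrable majorant

$$C(|y|+|y'|)^{1/2}\,|y|^{-2}|y'|^{-2}|y-y'|^{-2}.$$

So this expectation is a constant plus a boundedly convergent function. Let $c_\varepsilon$ be the sum of the two constants.

*The form.* With $W=X+Y$, the regularised quadratic form at $e^Wv$ equals $\int e^{2W}|\nabla v|^2+\langle\tilde Z,|v|^2\rangle$, where

$$\tilde Z=e^{2W}\big(\lambda\xi+c_\varepsilon-\Delta W-|\nabla W|^2\big).$$

By the preceding steps, $W$ converges in $\mathcal C^{\frac12-}$ and $\tilde Z$ converges in $\mathcal C^{-\frac12-}$. This is the analogue of Assumption 1 in [27]. The forms converge in norm on $H^1$ and are uniformly coercive after a shift. This gives norm resolvent convergence to an operator $A$ with compact resolvent and form domain $e^WH^1$.

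Write the limit of $\tilde Z$ as $\operatorname{div}b$ plus a constant, with $b\in\mathcal C^{\frac12-}$. The eigenvalue problem for $v$ is then uniformly elliptic, in divergence form, with Hölder coefficients. By Harnack's inequality and Schauder theory, its principal eigenfunction $v_0$ is positive and lies in $\mathcal C^{\frac32-}$. Set $\varphi=e^Wv_0$. Testing the equation for $v_0$ against $v_0|v|^2$ gives (2). ☐
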